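\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Decoding Full-Length Reed-Solomon Codes]{A Square-Root Threshold for Decoding Full-Length Reed-Solomon Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The complexity of decoding Reed-Solomon codes with evaluation set $\F_q$ or $\F_q^*$ is studied. For a code of length $n$, dimension $k$ and fixed rate, the problem is to decide whether a word lies within distance $n-k-\delta$ of the code. In every fixed characteristic this problem is shown to be NP-complete under deterministic reductions, already for $\delta\le n^{1/2+\varepsilon}$. In particular, maximum-likelihood decoding of primitive Reed-Solomon codes in characteristic two is NP-complete. The exponent $1/2$ is best possible unless $\mathrm P=\mathrm{NP}$: for $\delta\le c\sqrt n/\log n$ the problem is solved in polynomial time over every finite field. Under the exponential time hypothesis, the threshold $\sqrt n$ is correct up to a power of $\log n$.
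\end{abstract}
\maketitle

\section{Introduction}

Let $\F_q$ be a finite field of characteristic $p$, and let $C\subseteq\F_q^n$ be a linear code. For a word $u\in\F_q^n$, the least Hamming distance from $u$ to a codeword is its \emph{error distance} $d(u,C)$. The largest value of $d(u,C)$ is the \emph{covering radius}, and the words attaining it are the \emph{deep holes}. The decision form of \emph{maximum-likelihood decoding} asks whether $d(u,C)$ is at most a given integer.

\begin{definition}
For $D\subseteq\F_q$ with $|D|=n$ and $0<k<n$, the Reed-Solomon (RS) code with evaluation set $D$ is
\[
RS(D,k)=\{(f(s))_{s\in D}\mid f\in\F_q[x],\ \deg f<k\}.
\]
We call it \emph{full-length} if $D=\F_q$ (the extended code) or $D=\F_q^*$ (the primitive code).
\end{definition}

The covering radius of $RS(D,k)$ is $n-k$. It is therefore convenient to write the decoding question as
\begin{equation}\label{question}
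d(u,RS(D,k))\le n-k-\delta\ ?
\end{equation}
We call $\delta\ge1$ the \emph{gap}. When the evaluation set is part of the input, this question is known to be hard. Guruswami and Vardy~\cite{GV05} proved NP-completeness for $\delta=1$, and Gandikota, Ghazi and Grigorescu~\cite{GGG18} reached gaps of order $\log n/\log\log n$. Recently this was improved to a power of $n$.

\begin{prop}[\cite{WZ26}]\label{WZ}
For every rational $0<\alpha<1/2$, question~\eqref{question} with $\delta=\lfloor n^\alpha\rfloor$ is NP-complete. The hard codes have rate tending to $1/2$, and their alphabets have size $2^{\Theta(n^\eta\log n)}$ for a constant $0<\eta<1$.
\end{prop}

All these reductions store the hard instance in the set $D$, which is a tiny part of the field. For a full-length code only the received word can carry the instance. Cheng and Wan~\cite{CW07,CW10} showed that \emph{finding} a nearest codeword of such a code is as hard as certain discrete logarithms. This does not give NP-hardness, and it says nothing about the decision problem. In fact, for $D=\F_q$ the case $\delta=1$ is easy at any fixed rate, because the deep hole conjecture of Cheng and Murray~\cite{CM07} has been proved for large $q$~\cite{CH26}. The following problem is discussed in~\cite{CW10} and is listed as open in~\cite{WZ26}, as is hardness over alphabets of polynomial size.

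\begin{prob}\label{prob}
Is maximum-likelihood decoding of full-length RS codes NP-hard?
\end{prob}

We answer this question and locate the gap at which the hardness begins. Throughout the paper, $R\in(0,1)$ is a fixed rational number and
\[
C=RS(D,k),\qquad k=\lfloor Rn\rfloor,\qquad r=n-k,
\]
where either $D=\F_q$ throughout or $D=\F_q^*$ throughout. An instance of~\eqref{question} consists of the field, the word $u$ and the gap $\delta$.

\begin{thm}[NP-completeness]\label{main:NP}
Fix a prime $p$ and $\varepsilon>0$. For the full-length codes $C$ over fields of characteristic $p$, question~\eqref{question} with $\delta\le n^{1/2+\varepsilon}$ is NP-complete under deterministic polynomial-time many-one reductions.
\end{thm}

There is only one code $C$ for each field. So preprocessing the code cannot help, unless $\mathrm{NP}\subseteq\mathrm{P/poly}$. The factor $n^\varepsilon$ can be reduced under the exponential time hypothesis (ETH) of~\cite{IP01}, which implies that 3-SAT with $\nu$ variables cannot be solved in time $2^{o(\nu)}$.

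\begin{thm}[Hardness near $\sqrt n$]\label{main:ETH}
Assume ETH and fix a prime $p$. There is a constant $c_1$ such that, for the full-length codes $C$ in characteristic $p$, question~\eqref{question} with $\delta\le\sqrt n(\log n)^{c_1}$ has no polynomial-time algorithm.
\end{thm}

Just below $\sqrt n$ the question is decided by linear algebra. The syndrome of a word $u\notin C$ has a Hankel rank $\rho(u)$ and a minimal recurrence $A_u$, which is a binary form of degree $\rho(u)$. Both are defined in Section~\ref{sec:split}.

\begin{thm}[Small gaps]\label{main:P}
Let $q$ be any prime power that is large in terms of $R$, and let $1\le\delta\le R\sqrt q/(11\log_2q)$. A word $u\notin C$ satisfies $d(u,C)\le r-\delta$ if and only if $\rho(u)>\delta$ or $A_u$ is, up to a scalar, a product of distinct factors $X-sY$ with $s\in D$. In particular, for these gaps question~\eqref{question} is decidable in polynomial time.
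\end{thm}

Thus the gaps of Proposition~\ref{WZ} are all easy for full-length codes. The restriction of~\eqref{question} to $\delta\le n^\alpha$ is in P for $\alpha<1/2$ and NP-complete for $\alpha>1/2$.

We briefly describe the hardness proof. For words defined by rational functions, the error distance is governed by the completely split polynomials in a residue class, and these can be studied with characters. This technique is used in~\cite{CW07} and~\cite[Section~5]{ZW17}. We also use a large pool of auxiliary points which can meet every condition outside a quotient group, as is done in~\cite{WZ26}. The difficulty at full length is that all field elements are available to a decoder. For a modulus of degree well below $\sqrt q$, Weil's bound then shows that the quotient is trivial. We take $q=Q^2$ and a modulus of degree larger than $Q$, where Weil's bound is vacuous. The main step is to describe the characters that are trivial on $\F_q\setminus\F_Q$ and to estimate all the others. The estimate combines affine symmetry with a positivity argument in the style of Ihara~\cite{Iha81}. The description uses cyclotomic cosets, which play a similar role in the work of Lauter~\cite{Lau99} and Auer~\cite{Auer00} on ray class fields.

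The paper has four more sections. Section~\ref{sec:split} relates error distances to split polynomials, and Section~\ref{sec:small} proves Theorem~\ref{main:P}. Section~\ref{sec:char} studies characters beyond the range of Weil's bound. Section~\ref{sec:NP} gives the reduction and proves Theorems~\ref{main:NP} and~\ref{main:ETH}.

\section{Error Distances and Split Polynomials}\label{sec:split}

We write $\Tr_{q/Q}$ for the trace from $\F_q$ to a subfield $\F_Q$, and $\e(z)=\exp(2\pi iz/p)$ for $z\in\F_p$. The group of $N$-th roots of unity is $\mu_N$.

\subsection{Syndromes}
Let $\HH_j$ be the space of forms of degree $j$ in $\F_q[X,Y]$. The \emph{syndrome} of $u$ is the linear functional on $\HH_{r-1}$ given by
\[
\sigma_u(F)=\sum_{s\in\F_q}u_sF(s,1)\ \text{ if }D=\F_q,\qquad
\sigma_u(F)=\sum_{s\in\F_q^*}su_sF(s,1)\ \text{ if }D=\F_q^*.
\]
The map $u\mapsto\sigma_u$ is surjective and has kernel $C$. For a functional $\sigma$ on $\HH_{r-1}$, let $\Ann(\sigma)$ be the homogeneous ideal whose part of degree $j$ is $\{P\in\HH_j\mid\sigma(P\HH_{r-1-j})=0\}$ for $j<r$, and $\HH_j$ for $j\ge r$. The following facts are classical. See~\cite[Section~1.3]{IK99}, and see~\cite{Fan26} for their use in the study of deep holes.

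\begin{prop}[Sylvester, Macaulay]\label{apolar}
If $\sigma\ne0$, then $\Ann(\sigma)=(A,B)$ for coprime forms with $\deg A=\rho\le\deg B=r+1-\rho$. The pairing $\sigma(P_1P_2)$ on $\HH_j\times\HH_{r-1-j}$ has rank $\min(j+1,\rho,r-j)$. Conversely, any two coprime forms whose degrees are positive and sum to $r+1$ generate $\Ann(\sigma)$ for some $\sigma\neq0$, unique up to a scalar.
\end{prop}

We write $\rho(\sigma)=\rho$ and $\rho(0)=0$. For $\sigma=\sigma_u$ we write $\rho(u)=\rho$ and $A_u=A$. These can be computed by linear algebra. A form is called \emph{split} if it is a nonzero scalar multiple of $\prod_{s\in I}(X-sY)$ for a subset $I\subseteq D$.

\begin{lem}\label{distance}
For $w<r$, we have $d(u,C)\le w$ if and only if $\Ann(\sigma_u)$ contains a split form of degree $w$.
\end{lem}
\begin{proof}
Let $|I|=w$. The word $u$ agrees with a codeword outside $I$ if and only if $\sigma_u$ is a linear combination of the evaluations at the points of $I$. This holds if and only if $\sigma_u$ vanishes on their common kernel, which is $\prod_{s\in I}(X-sY)\cdot\HH_{r-1-w}$.
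\end{proof}

\subsection{Hayes characters}
Let $h\in\F_q[x]$ be nonzero and let $m\ge0$. Following Hayes~\cite{Hay65}, put
\[
\mathbb U_m=(1+z\F_q[z])/(1+z^{m+1}\F_q[z]),\qquad
\mathbb G(h,m)=(\F_q[x]/h)^*\times\mathbb U_m .
\]
The \emph{class} of a monic polynomial $P$ prime to $h$ is $(P\bmod h,\ z^{\deg P}P(1/z))$. Characters of $\mathbb G(h,m)$ are called characters modulo $(h,m)$. They are extended by zero to polynomials not prime to $h$. A \emph{twist} of a character $\eta$ is a map $P\mapsto\xi^{\deg P}\eta(P)$ with $|\xi|=1$. The twisted characters are exactly the multiplicative maps of modulus one, on monic polynomials prime to $h$, that depend only on the degree and the class. Let $\Lambda$ be the von Mangoldt function of $\F_q[x]$.

\begin{prop}[Weil; see~\cite{Hay65,Wan97}]\label{weil}
Let $\eta$ be a twist of a nontrivial character modulo $(h,m)$. There are at most $\deg h+m$ numbers $\omega_i$, with $|\omega_i|\le\sqrt q$, such that
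\[
\sum_{P\text{ monic},\ \deg P=j}\Lambda(P)\eta(P)=-\sum_i\omega_i^j\qquad\text{for all }j\ge1.
\]
\end{prop}

Let $I\subseteq\F_q$ contain no root of $h$. We say that $\eta$ is \emph{constant} (or \emph{trivial}) on $I$ if the function $s\mapsto\eta(x-s)$ is. The \emph{energy} of $\eta$ on $I$ is
\[
\En_I(\eta)=\min_{|\xi|=1}\sum_{s\in I}|\xi\eta(x-s)-1|^2=2|I|-2\Big|\sum_{s\in I}\eta(x-s)\Big|.
\]
It increases with $I$, and $\En_I(\eta^M)\le M^2\En_I(\eta)$.

\begin{lem}\label{sieve}
Let $T$ be monic of degree $w$ and prime to $h$, where $0<w<|I|$. Put $\varrho=w/|I|$, and let $\Omega$ be the group of characters modulo $(h,m)$ that are constant on $I$. Suppose that
\begin{enumerate}
\item for each $\eta\in\Omega$, the twist of $\eta$ that is trivial on $I$ takes the value $1$ at $T$;
\item $\sum\exp\big(-\tfrac12\varrho(1-\varrho)\En_I(\eta)\big)<1/(q+1)$, where the sum is over the cosets $\eta\Omega\ne\Omega$.
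\end{enumerate}
Then the class of $T$ contains a product of $w$ distinct factors $x-s$ with $s\in I$.
\end{lem}
\begin{proof}
Select each $s\in I$ independently with probability $\varrho$. The probability that the product of the selected factors has degree $w$ and lies in the class of $T$ is
\[
\frac1{|\mathbb G(h,m)|}\sum_\eta\overline{\eta(T)}\int_{|\xi|=1}\xi^{-w}\prod_{s\in I}\big(1-\varrho+\varrho\,\xi\eta(x-s)\big)\,d\xi,
\]
where $d\xi$ is the uniform probability measure. By (1), each $\eta\in\Omega$ contributes to the sum the probability that exactly $w$ elements are selected. This is at least $1/(q+1)$, since $w$ is the mode of the binomial distribution. For $|z|=1$ we have $|1-\varrho+\varrho z|^2=1-\varrho(1-\varrho)|z-1|^2$. So any other $\eta$ contributes at most $\exp(-\frac12\varrho(1-\varrho)\En_I(\eta))$ in absolute value. This bound depends only on $\eta\Omega$, and (2) shows that the total is positive.
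\end{proof}

\section{Decoding with a Small Gap}\label{sec:small}

In this section we prove Theorem~\ref{main:P}. Let $\sigma=\sigma_u$ and $\Ann(\sigma)=(A,B)$ with $\deg A=\rho$. Put $j=\lfloor R\sqrt q/10\rfloor$, so that $j>\delta\log_2q$. There are three cases. The second is of a familiar type (compare~\cite{LW20,Gao22}). The third contracts $\sigma$ by linear factors, an operation also used in~\cite{CH26}.

\begin{proof}[Proof of Theorem~\ref{main:P}]
\emph{Case 1: $\rho\le\delta$.} Here $\deg B>r-\delta$, so every form of degree $r-\delta$ in $\Ann(\sigma)$ is a multiple of $A$. A split one exists if and only if $A$ is split. Now apply Lemma~\ref{distance}.

\emph{Case 2: $\delta<\rho<j$.} We find a split form of degree $w=r+1-\rho\le r-\delta$ in $(A,B)$. Let $h=A(x,1)$, let $Y^\mu$ be the exact power of $Y$ dividing $A$, and put $m=\max(\mu-1,0)$. We may assume that $T=B(x,1)$ is monic of degree $w$. Indeed, if $\mu>0$ then $Y\nmid B$, and if $\mu=0$ we can add a multiple of $AX^{w-\rho}$ to $B$. Any monic polynomial of degree $w$ in the class of $T$ modulo $(h,m)$ homogenizes to an element of $(A,B)$.

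Let $I$ be $D$ with the roots of $h$ removed. By Proposition~\ref{weil}, each nontrivial character has
\[
\En_I(\eta)\ge2(q-1-\rho)-2(q/10+1)\ge q.
\]
There are at most $q^\rho$ characters, and $w/|I|\to1-R$. So Lemma~\ref{sieve} applies with $\Omega$ trivial.

\emph{Case 3: $\rho\ge j$.} For a form $F$, write $F\sigma$ for the functional $P\mapsto\sigma(FP)$. Clearly $\rho(F\sigma)\ge\rho(\sigma)-\deg F$.

Suppose that $\sigma'$ is a functional on $\HH_{r'-1}$ with $r'\ge2j$ and $\rho(\sigma')\ge j$. We claim that $\rho((X-sY)\sigma')\ge j$ for all but at most $j$ values of $s$. This is clear if $\rho(\sigma')>j$. Otherwise the part of degree $j$ of $\Ann(\sigma')$ is spanned by one form $A'$, and the rank can drop only if $X-sY$ divides $A'$.

At least $k>j$ points of $D$ remain unused at each stage. So we can choose, one factor at a time, a split form $P_0$ of degree $r-\delta-2j$ such that $\sigma'=P_0\sigma$ has $\rho(\sigma')\ge j$. This functional is defined on $\HH_{\delta-1+2j}$.

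Take two disjoint sets of $\lfloor k/2\rfloor$ unused points. Let $P_1$ and $P_2$ range over the products of $j$ distinct factors $X-sY$ from the first and the second set, respectively. Each has
\[
N_1=\binom{\lfloor k/2\rfloor}{j}\ge(4\sqrt q)^j
\]
possible values. The number of pairs with $P_0P_1P_2\in\Ann(\sigma)$ is
\[
q^{-\delta}\sum_{F\in\HH_{\delta-1}}\ \sum_{P_1,P_2}\e\big(\Tr_{q/p}\sigma'(FP_1P_2)\big).
\]
The inner sum is $N_1^2$ for $F=0$. For $F\ne0$, the pairing $\sigma'(FP_1P_2)$ on $\HH_j\times\HH_j$ has rank at least $j-\delta+1$ by Proposition~\ref{apolar}. By orthogonality, the matrix of values of the character on $\HH_j\times\HH_j$ then has operator norm at most $q^{j+1-(j-\delta+1)/2}$. So the inner sum is at most $N_1q^{(j+\delta+1)/2}$ in absolute value. The count is positive because $4^j>q^{2\delta}\ge q^{(3\delta+1)/2}$. By Lemma~\ref{distance}, $d(u,C)\le r-\delta$.
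\end{proof}

\section{Characters beyond the Weil Range}\label{sec:char}

\subsection{Parameters}\label{sec:par}
Fix $p$. Let $y$ be a large power of $p$ and let $1\le J\le y$ be an integer. All estimates below are for $y\to\infty$, uniformly in $J$, with constants depending on $p$ and $R$. Put
\[
(\pi_1,\pi_2,\pi_3)=(3,5,7),\qquad \ell_i=\frac{y^{\pi_i}-1}{(y-1)\gcd(\pi_i,y-1)},\qquad L=\ell_1\ell_2\ell_3 .
\]
Then $y\le\ell_i<y^{\pi_i}$, and $y$ has order exactly $\pi_i$ modulo each prime factor of $\ell_i$. The same is true of $Q_0=y^{37}$. Hence $\ell_1,\ell_2,\ell_3$ and $Q_0-1$ are pairwise coprime. Define
\[
K=\F_{Q_0^{105}},\qquad Q=|K|^J=p^a,\qquad q=Q^2=y^{7770J},\qquad N=(Q_0-1)L,
\]
\[
Z=\mu_N=\F_{Q_0}^*\cdot\mu_L\subset K,\qquad \Sigma=\F_Q\setminus(Z\cup\{0\}),\qquad D_0=\F_q\setminus\F_Q,
\]
\[
\Pi=x^{N+1}-x,\qquad h=\prod_{b\in\Sigma}(x-b)^2,\qquad m_0=14py^2L,\qquad m_1=m_0+6 .
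\]
Let $M$ be the least power of $p$ with $M\ge16N$. Let $\kappa=2$ for odd $p$ and $\kappa=3$ for $p=2$. Finally, choose the integer $m$ so that
\begin{equation}\label{m}
0\le m-\frac{(Q+1)(N+m_0)}{\kappa}<M\qquad\text{and}\qquad M\mid w_0:=r-\deg h-m .
\end{equation}
We record the sizes:
\[
m_1=O(y^{17}),\qquad y^{37}<N<y^{52},\qquad Q\ge N^{70},\qquad \log q=O(y\log y),
\]
\[
m=(1+o(1))QN/\kappa\le QN,\qquad w_0=(1-R+o(1))q .
\]

The map $P\mapsto(P(b),P'(b)/P(b))$ identifies $(\F_q[x]/(x-b)^2)^*$ with $\F_q^*\times\F_q$. So every character modulo $(h,m)$ has the form
\begin{equation}\label{shape}
\eta(P)=\psi(P)\prod_{b\in\Sigma}\chi_b(P(b))\,\e\Big(\Tr_{q/p}\frac{c_bP'(b)}{P(b)}\Big),
\end{equation}
where $\psi$ is a character of $\mathbb U_m$, each $\chi_b$ is a character of $\F_q^*$, and $c_b\in\F_q$.

\subsection{Characters that are not constant on $D_0$}
The group $\Aff(\F_Q)$ of maps $x\mapsto\alpha x+\beta$ over $\F_Q$ acts simply transitively on $D_0$. If the polynomial part of the modulus is a power of $x^Q-x$, it also acts on twisted characters, sending $\eta$ to $P\mapsto\eta(\alpha^{-\deg P}P(\alpha x+\beta))$. This action permutes the values on $D_0$, and it permutes the components $\chi_b$, $b\in\F_Q$.

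\begin{lem}\label{gap}
If $\eta$ is a character modulo $(h,m)$ and $\eta^M\ne1$, then $\En_{D_0}(\eta)\ge q/(128M^2)$.
\end{lem}
\begin{proof}
Since $M$ is a power of $p$, we may regard $\eta^M$ as a character modulo $(x^Q-x,m')$ with $m'=\lfloor m/M\rfloor\le Q/16$. Denote its components by $\chi_b$, $b\in\F_Q$, and note that $\chi_0=1$. It suffices to show that $\En_{D_0}(\eta^M)\ge q/128$. If all $\chi_b$ are trivial, then $\eta^M$ is a nontrivial character modulo $(1,m')$, and Proposition~\ref{weil} gives energy at least $q$.

Now suppose that some $\chi_b$ is nontrivial, and that some twist $\eta_1$ of $\eta^M$ satisfies $\sum_{s\in D_0}|\eta_1(x-s)-1|^2<q/128$. The $\chi_b$ generate a cyclic group whose order has a prime factor $l\ne p$. Passing to its quotient of order $l$, we obtain from $b\mapsto\chi_b$ a nonconstant function $\F_Q\to\F_l$. The orbit of this function under $\Aff(\F_Q)$ spans a space of dimension at least $Q-1$. Indeed, over $\overline{\F}_l$ the span is translation invariant, so it contains a nontrivial additive character of $\F_Q$, and by scaling it contains all of them.

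Choose $Q-1$ elements of the orbit of $\eta_1$ whose functions are linearly independent, and multiply them in pairs. This gives $\mathcal N=\binom{Q-1}2$ twisted characters $\zeta_1,\dots,\zeta_{\mathcal N}$, no two of which are twists of each other.

Let $\zeta$ be the quotient of two of them. By the triangle inequality, $\sum_{s\in D_0}|\zeta(x-s)-1|^2\le q/8$. Hence
\[
\operatorname{Re}\sum_{s\in D_0}\zeta(x-s)\ge\frac{15q}{16}-Q .
\]
Apply Proposition~\ref{weil} to $\zeta$ and put $z_i=-\omega_i/Q$. There are at most $17Q/16$ numbers $z_i$, they lie in the unit disc, and $\operatorname{Re}\sum z_i\ge15Q/16-1$. On the unit disc $\operatorname{Re}z^2\ge2(\operatorname{Re}z)^2-1\ge4\operatorname{Re}z-3$. So $\operatorname{Re}\sum z_i^2\ge9Q/16-4\ge Q/2$, which means that
\[
\operatorname{Re}\sum_{\deg P=2}\Lambda(P)\zeta(P)\le-\frac{qQ}2 .
\]
Since $\sum_{\deg P=2}\Lambda(P)=q^2$, it follows that
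\[
0\le\sum_{\deg P=2}\Lambda(P)\Big|\sum_i\zeta_i(P)\Big|^2\le\mathcal Nq^2-\mathcal N(\mathcal N-1)\frac{qQ}2 .
\]
Thus $\mathcal N\le2Q+1$, a contradiction.
\end{proof}

\begin{lem}\label{tail}
Fix $c_0>0$. Let $\eta$ run over representatives of the nontrivial cosets of the group of characters modulo $(h,m)$ that are constant on $D_0$. Then
\[
\sum_\eta\exp(-c_0\En_{D_0}(\eta))\le\exp(-N^2).
\]
\end{lem}
\begin{proof}
There are at most $q^{2Q+m}\le2^{QN^2}$ characters. By Lemma~\ref{gap}, those with $\eta^M\ne1$ contribute at most $2^{QN^2}\exp(-c'Q^2/N^2)$ for a constant $c'>0$. This is negligible.

For the others, consider the twisted characters modulo $((x^Q-x)^2,m)$ whose $M$-th power is trivial. Their restrictions to $D_0$ form a group $\mathcal C$ of functions from $D_0$ to the complex $M$-th roots of unity. It is invariant under $\Aff(\F_Q)$, and $|\mathcal C|\le Mq^{2Q+m}\le2^{QN^2}$. The \emph{weight} of a function is the number of points where it differs from $1$.

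Suppose $\eta^M=1$. Let $\xi$ attain the minimum in $\En_{D_0}(\eta)$, and let $\xi_0$ be an $M$-th root of unity nearest to $\xi$. The function $s\mapsto\xi_0\eta(x-s)$ is a nontrivial element of $\mathcal C$, and it determines the coset of $\eta$. If it has weight $W$, then $\En_{D_0}(\eta)\ge4W/M^2$, because $|\xi\eta(x-s)-1|\ge2/M$ at each of these $W$ points.

It remains to count the elements of each weight. Choosing points one at a time, we find $I\subseteq D_0$ with $|I|\le\log_2|\mathcal C|\le QN^2$ such that restriction to $I$ is injective on $\mathcal C$. Every image of $I$ under $\Aff(\F_Q)$ has the same property. By averaging, an element of weight $W$ has weight at most $W|I|/|D_0|\le2WN^2/Q$ on one of these images. Hence a nontrivial element has $W\ge Q/(2N^2)$, and the number of elements of weight $W$ is at most
\[
q\,(|I|M)^{2WN^2/Q}\le q\exp(2WN^3/Q).
\]
As $M=O(N)$ and $Q\ge N^{70}$, the total contribution is at most $q^2\exp(-c''Q/N^4)$ for a constant $c''>0$. The lemma follows.
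\end{proof}

\subsection{Characters that are constant on $D_0$}
For $g=\sum_\nu g_\nu x^\nu\in\F_Q[x]$ and $s\in\F_q$, put
\[
H_g(s)=\sum_\nu g_\nu\sum_{\alpha+\beta=\nu}s^{\alpha+Q\beta}\in\F_Q .
\]
Let $G=xg$ and $f=G/(x^Q-x)$. Then $H_g(s)=(G(s)-G(s^Q))/(s-s^Q)$ on $D_0$, and $H_g(s)=G'(s)$ on $\F_Q$. At a root $s\in\F_Q$ of $G$, the rational function $f$ has the value $-G'(s)$. Therefore
\begin{equation}\label{boundary}
\Tr_{q/Q}f(s)+H_g(s)=\begin{cases}0,&s\in D_0,\\-G'(s),&s\in\F_Q\text{ and }G(s)=0.\end{cases}
\end{equation}
This identity produces characters that are trivial on $D_0$ but not on $Z$. We shall show that every character trivial on $D_0$ is controlled by it.

An \emph{exponent} is an integer $0\le E\le q-2$, with base-$p$ digits $E_0,\dots,E_{2a-1}$. We also write $E=\alpha+Q\beta$ with $0\le\alpha,\beta<Q$. The \emph{conjugates} of $E$ are the residues of $p^iE$ modulo $q-1$, that is, the rotations of its digits. We call $E$ \emph{long} if no conjugate lies in $[0,m]$.

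Let $c$ be the least integer with $p^c>2N$, so that $a>2c+8$. An integer $0\le\nu\le Q-2$ is \emph{small} if $\nu<p^{c+4}$. Let $\nu^{(i)}$ be the residue of $p^{-i}\nu$ modulo $Q-1$. For $0\le i<a$ it is given by
\begin{equation}\label{rot}
\nu^{(i)}=\lfloor\nu/p^i\rfloor+(\nu\bmod p^i)\,p^{a-i}.
\end{equation}

\begin{lem}\label{long}
\begin{enumerate}
\item Let $c+4\le j\le a$, $\alpha=p^j-1$ and $0\le\beta\le Q-2$. Interchange the $i$-th digits of $\alpha$ and $\beta$ for all odd $i<j$. The resulting exponent has no conjugate in $[0,2QN]$. The same holds for any exponent obtained from it by changing the digits in positions $0$ and $a$.
\item Let $\alpha,\beta\ge1$ with $\alpha+\beta$ small, and let $v_p$ be the $p$-adic valuation. If $Q\min(\alpha/p^{v_p(\beta)},\beta/p^{v_p(\alpha)})>m$, then $\alpha+Q\beta$ is long.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The digits $E_i$ for even $0<i<j$, and $E_{a+i}$ for odd $i<j$, equal $p-1$. So a cyclic run of zeros has length at most $a-j+3<a-c$. A number below $p^{a+c}$ has $a-c$ leading zeros.

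(2) The least conjugate is prime to $p$, so it is a rotation starting at a nonzero digit. If this is not the lowest nonzero digit of $\alpha$ or of $\beta$, then the conjugate is at least $p^{2a-c-4}>m$. Otherwise it is $(\alpha+Q\beta)/p^{v_p(\alpha)}$ or $(\beta+Q\alpha)/p^{v_p(\beta)}$.
\end{proof}

Let $E^*(\nu)$ be the exponent in (1) for $j=a$ and $\beta=\nu$. If $\nu$ is not small, let $E^\circ(\nu)$ be the exponent in (1) for $j=\lfloor\log_p\nu\rfloor$ and $\beta=\nu-p^j+1$. Both are long and congruent to $\nu$ modulo $Q-1$.

\begin{prop}\label{classify}
Let $\eta$ be a twisted character modulo $(h,m)$ that is trivial on $D_0$. Then there are an $M$-th root of unity $\xi$, a character $\psi$ of $\mathbb U_m$, and $U\in\F_Q[x]$ of degree at most $m_1$ such that
\begin{equation}\label{form}
\eta(P)=\xi^{\deg P}\psi(P)\,\e\Big(\Tr_{q/p}\sum_{b\in\Sigma}\Pi(b)U(b)\frac{P'(b)}{P(b)}\Big).
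\end{equation}
Moreover, $\eta(x-b)=\e(-N\Tr_{Q/p}U(b))$ for all $b\in Z$.
\end{prop}
\begin{proof}
By Lemma~\ref{gap}, the underlying untwisted character has trivial $M$-th power. So all $\chi_b$ in~\eqref{shape} are trivial, and the twisting factor satisfies $\xi^M=1$. Let $G\in\F_q[x]$ be the polynomial of degree less than $Q$ that equals $c_b$ on $\Sigma$ and vanishes on $Z\cup\{0\}$. Then $\Pi\mid G$. Write
\[
G=xg,\qquad g=\sum_{\nu=0}^{Q-2}g_\nu x^\nu,\qquad f=\frac G{x^Q-x}=\sum_{b\in\Sigma}\frac{c_b}{b-x}.
\]
With $\psi_1(s)=\xi\psi(x-s)$, we have $\eta(x-s)=\psi_1(s)\,\e(\Tr_{q/p}f(s))$ for $s\notin\Sigma$. The values of $\psi_1$ are roots of unity of $p$-power order.

\emph{Step 1: linear relations.} Let $\mathcal O$ be the ring of Witt vectors of $\F_q$, with Teichm\"uller lifts $[s]$ and trace $\Tr:\mathcal O\to\mathbb Z_p$. For a long exponent $E$ and $\omega\in\mathcal O$, put $n_s=\Tr(\omega[s]^{-E})$ for $s\in\F_q^*$. By orthogonality, $\sum_sn_s[s]^i=0$ for $0\le i\le m$. Taking logarithms gives $\prod_s(1-[s]z)^{n_s}\equiv1\pmod{z^{m+1}}$ in $\mathcal O[[z]]$. We reduce modulo $p$ and use $\sum_sn_s=0$ to get
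\begin{equation}\label{relation}
\prod_{s\in\F_q^*}\psi_1(s)^{n_s}=1 .
\end{equation}
Let $E$ and $E'$ be long and congruent modulo $Q-1$. Their weights $n_s$ agree on $\F_Q^*$. On $D_0$ we have $\psi_1(s)=\e(-\Tr_{q/p}f(s))$. Dividing the two relations~\eqref{relation} and varying $\omega$, we find that
\[
\Phi(E)=\sum_{s\in D_0}s^{-E}\Tr_{q/p}f(s)
\]
takes the same value at $E$ and $E'$.

We compute $\Phi(E)$. Write $E=\nu+(Q-1)j$ with $0\le\nu\le Q-2$ and $0\le j\le Q$. Since $f(s)=g(s)/(s^{Q-1}-1)$, summing over cosets of $\F_Q^*$ gives
\[
\sum_{s\in D_0}s^{-E}f(s)=-g_\nu S_j,\qquad S_j=\sum_{z\in\mu_{Q+1}\setminus\{1\}}\frac{z^{-j}}{z-1}.
\]
For $1\le j\le Q$ we have $S_j-S_{j-1}=-\sum_{z\ne1}z^{-j}=1$. Also $j\equiv\nu-E_0\pmod p$. So the sum equals $g_\nu E_0$ plus a term depending only on $\nu$. Now apply this to the rotations of $E$ and add the Frobenius conjugates. We conclude that, for each $\nu$,
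\begin{equation}\label{linear}
\mathcal L(E)=\sum_{i=0}^{2a-1}\lambda_iE_i,\quad\text{where }\lambda_i=g_{\nu^{(i)}}^{\,p^i},\quad\text{is constant on long }E\equiv\nu\ (\mathrm{mod}\ Q-1).
\end{equation}
Note that $\lambda_0=g_\nu$ and $\lambda_{i+a}=\lambda_i^Q$.

\emph{Step 2: the coefficients of $g$ lie in $\F_Q$.} If $\nu\not\equiv-1\pmod p$, take $E=E^*(\nu)$. If $\nu\equiv-1\pmod p$ and $\nu$ is not small, take $E=E^\circ(\nu)$. In both cases $E_0=p-1$ and $E_a\le p-2$. So adding $Q-1$ lowers $E_0$ by one and raises $E_a$ by one. The new exponent is long by Lemma~\ref{long}(1), and~\eqref{linear} gives $g_\nu^Q=g_\nu$.

Let $\bar G$ be obtained from $G$ by raising its coefficients to the power $Q$, and suppose that $G\ne\bar G$. By what we have shown, $G-\bar G$ is a polynomial in $x^p$, hence a $p$-th power. It is divisible by the squarefree polynomial $\Pi$, and so by $\Pi^p$. Its degree is therefore $\nu+1$, where $\nu\ge pN$ is small and $\nu\equiv-1\pmod p$.

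Choose $\beta\equiv p\pmod{p^2}$ with $0\le\beta-\nu/(p+1)<p^2$, and let $\alpha=\nu-\beta$. Then $\min(\beta,\alpha/p)\ge pN/(p+1)-p$. Since $p/(p+1)>1/\kappa$, Lemma~\ref{long}(2) shows that $\alpha+Q\beta$ is long. So is its conjugate $\beta+Q\alpha$. Let $\alpha_i,\beta_i$ be the digits of $\alpha,\beta$. Then~\eqref{linear} gives
\[
\sum_{i=0}^{a-1}(\lambda_i^Q-\lambda_i)(\alpha_i-\beta_i)=0 .
\]
By~\eqref{rot}, for $0<i<a$ the number $\nu^{(i)}$ is either not small or divisible by $p$. Thus $\lambda_i\in\F_Q$ for these $i$. As $\alpha_0-\beta_0=p-1$, we get $g_\nu\in\F_Q$. This contradicts the choice of $\nu$.

\emph{Step 3: $\deg g\le N+m_1$.} Suppose that $\nu=\deg g\ge N+m_0+7$. Let $E=\alpha+Q\beta$ be long with $\alpha+\beta=\nu$. Let $\epsilon_i\in\{0,1\}$ be the carry into position $i$ in this addition, with $\epsilon_0=0$, and let $\nu_i$ be the digits of $\nu$. Modulo $p$, the sum of the digits in positions $i$ and $a+i$ is $\nu_i-\epsilon_i$ for $E$, and it is $\nu_i-1$ for $E^*(\nu)$. By Step~2 and~\eqref{linear},
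\[
\sum_{0\le i<a,\ \epsilon_i=0}\lambda_i=0 .
\]
We shall choose $E$ so that $\nu^{(i)}>\nu$ whenever $0<i<a$ and $\epsilon_i=0$. Then only the term $\lambda_0=g_\nu\ne0$ remains, which is a contradiction.

If $\nu$ is not small, take $E=E^\circ(\nu)$ and $j=\lfloor\log_p\nu\rfloor$. Interchanging digits does not affect the carries. For $i>j$ we have $\nu^{(i)}=\nu p^{a-i}>\nu$. For $0<i\le j$, the condition $\epsilon_i=0$ forces $\nu+1=p^i\nu'$ with $\nu'<p^{a-i}$. Then $Q-1-\nu^{(i)}=p^{a-i}-\nu'$, while $Q-1-\nu=p^i(p^{a-i}-\nu')$. So again $\nu^{(i)}>\nu$.

If $\nu$ is small, we choose $\alpha$ and $\beta$ as follows.
\begin{itemize}
\item If $p$ is odd or $\nu$ is even, take both prime to $p$ and within $2$ of $\nu/2$.
\item If $p=2$ and $\nu$ is odd, take $\beta\equiv2\pmod4$ within $2$ of $\nu/3$.
\end{itemize}
In both cases $p\nmid\alpha$, and the minimum in Lemma~\ref{long}(2) is at least
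\[
\frac\nu\kappa-2\ge\frac{N+m_0}\kappa+\frac13>\frac mQ .
\]
So $E$ is long. If $i>0$ and $\epsilon_i=0$, then $\nu\bmod p^i\ge\alpha\bmod p^i>0$. By~\eqref{rot}, either $i<c+4$ and $\nu^{(i)}\ge p^{a-i}>\nu$, or $i\ge c+4$ and $\nu^{(i)}=\nu p^{a-i}>\nu$. This completes Step~3. Thus $U=G/\Pi$ lies in $\F_Q[x]$ and has degree at most $m_1$, which proves~\eqref{form}.

\emph{Step 4: the values on $Z$.} Put $\Delta(s)=\psi_1(s)\,\e(-\Tr_{Q/p}H_g(s))$. By~\eqref{boundary}, $\Delta=1$ on $D_0$. Take the weights $n_s$ of Step~1 for $E=E^*(\nu)$. By Lemma~\ref{long}(1) they satisfy $\sum_sn_ss^i=0$ in $\F_q$ for $0\le i\le2QN$. The polynomial $H_g$ has degree at most $2QN$ in $s$. Together with~\eqref{relation}, this gives
\[
\prod_{s\in\F_Q^*}\Delta(s)^{\Tr(\omega[s]^{-\nu})}=1\qquad(\omega\in\mathcal O,\ 0\le\nu\le Q-2).
\]
Fix $b\in\F_Q^*$ and $\omega_0\in\mathcal O$ of trace $1$. Take $\omega=\omega_0[b]^\nu$ and multiply over $\nu$. The result is $\Delta(b)^{Q-1}=1$, and so $\Delta(b)=1$. For $b\in Z$, the second case of~\eqref{boundary} now gives $\eta(x-b)=\e(-\Tr_{Q/p}G'(b))$. Finally, $G'(b)=\Pi'(b)U(b)=NU(b)$.
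\end{proof}

\section{NP-Completeness of Full-Length Decoding}\label{sec:NP}

We reduce from the following problem, whose version for general graphs is due to Holyer~\cite{Hol81}.

\begin{prop}[\cite{Col84}]\label{colbourn}
It is NP-complete to decide whether the edges of a given tripartite graph can be partitioned into triangles.
\end{prop}

Both hardness theorems follow from the next statement.

\begin{thm}\label{reduction}
Let $y$ be a power of $p$ that is large in terms of $p$ and $R$, let $1\le J\le y$, and let $q=y^{7770J}$. From a tripartite graph with at most $y$ edges one can compute, deterministically in time $q^{O(1)}$, a word $u$ and a gap $1\le\delta\le y^{53}\sqrt q$ with the following property: $d(u,C)\le r-\delta$ if and only if the edges of the graph can be partitioned into triangles.
\end{thm}

\subsection{The construction}
We keep the notation of Section~\ref{sec:par}. All fields and elements needed can be found by exhaustive search in time $q^{O(1)}$. Let $\theta$ generate $K^*$, and put $\Gamma=\theta\mu_L\subseteq\Sigma$. The order of $\theta^L$ exceeds $\sqrt{|K|}$, so $\theta^L$ generates the field $K$ over $\F_p$.

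Delete isolated vertices and identify the $i$-th part of the graph with a subset of $\mu_{\ell_i}$. A point $b=\theta\zeta_1\zeta_2\zeta_3\in\Gamma$, with $\zeta_i\in\mu_{\ell_i}$, stands for the triple $(\zeta_1,\zeta_2,\zeta_3)$. Its power $b^{\ell_i}$ records exactly the two coordinates other than $\zeta_i$. So the edges avoiding the $i$-th part become a subset $\mathcal T_i$ of $\Gamma^{\ell_i}=\{b^{\ell_i}\mid b\in\Gamma\}$.

We may assume that the three sets $\mathcal T_i$ have the same size $t\ge1$. A partition into triangles is then a set $S\subseteq\Gamma$ of size $t$ which $b\mapsto b^{\ell_i}$ maps onto $\mathcal T_i$ for each $i$. By linear algebra, find $\gamma\in\F_p^\Gamma$ such that
\begin{equation}\label{marginal}
\sum_{b\in\Gamma,\ b^{\ell_i}=z}\gamma_b=\begin{cases}1,&z\in\mathcal T_i,\\0,&z\in\Gamma^{\ell_i}\setminus\mathcal T_i,\end{cases}\qquad i=1,2,3 .
\end{equation}
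The indicator function of a partition is a solution. If there is no solution, or if the sizes of the $\mathcal T_i$ differ, we output the deep hole $(s^k)_{s\in D}$ and $\delta=1$.

Put $\gamma_b=0$ for $b\notin\Gamma$, and fix $\vartheta\in\F_q$ with $\Tr_{q/Q}\vartheta=1$. By the Chinese remainder theorem, there is a polynomial $T$ with
\[
\deg(T-x^{w_0})<\deg h,\qquad T(b)=1,\qquad T'(b)=\vartheta\gamma_b/\Pi(b)\qquad(b\in\Sigma).
\]
Its class in $\mathbb U_m$ is trivial, as $\deg h<w_0-m$. For every $U\in\F_Q[x]$ it satisfies
\begin{equation}\label{pairing}
\Tr_{q/p}\sum_{b\in\Sigma}\Pi(b)U(b)\frac{T'(b)}{T(b)}=\sum_{b\in\Gamma}\gamma_b\Tr_{Q/p}U(b).
\end{equation}

Let $A$ be $Y^{m+1}$ times the homogenization of $h$, and let $B$ be the homogenization of $T$. These forms are coprime, and their degrees sum to $r+1$ by~\eqref{m}. Using Proposition~\ref{apolar} and linear algebra, we compute a word $u$ with $\Ann(\sigma_u)=(A,B)$. Set
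\[
w=w_0+t,\qquad \delta=r-w=\deg h+m-t\le y^{53}Q .
\]
By Lemma~\ref{distance}, $d(u,C)\le w$ if and only if there are a product $P$ of $w$ distinct factors $x-s$ with $s\in D$, and a monic polynomial $v$ of degree $t$, such that
\begin{equation}\label{goal}
P\equiv Tv\pmod h\qquad\text{and}\qquad\deg(P-Tv)<w-m .
\end{equation}

\subsection{From a partition to a close codeword}
The next lemma shows how the set $Z$ singles out the three maps $b\mapsto b^{\ell_i}$.

\begin{lem}\label{grid}
Let $U\in\F_Q[x]$ have degree at most $m_1$, and put $\varphi(b)=\Tr_{Q/p}U(b)$ for $b\in K$. There are at most $|K|^{m_1+1}$ such functions, and each satisfies one of the following.
\begin{enumerate}
\item $\sum_{b\in Z}|\xi\e(\varphi(b))-1|^2\ge Q_0$ whenever $|\xi|=1$.
\item $\varphi$ is constant on $Z$, and $\varphi(b)=\sum_{i=1}^3\varphi_i(b^{\ell_i})$ on $K$ for some functions $\varphi_i:K\to\F_p$.
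\end{enumerate}
\end{lem}
\begin{proof}
Take traces of the coefficients down to $K$ and use $\Tr(z^p)=\Tr(z)$. This gives $\varphi(b)=\Tr_{K/\F_p}\sum_{j\le m_1}\lambda_jb^j$ with $\lambda_j\in K$, where $j=0$ or $p\nmid j$. The count follows.

Suppose that $\Tr_{K/\F_{Q_0}}(\lambda_j\zeta^j)\ne0$ for some $j\ge1$ and $\zeta\in\mu_L$. Then $s\mapsto\varphi(\zeta s)$ is the trace of a nonconstant polynomial over $\F_{Q_0}$ whose degree is prime to $p$ and at most $m_1$. By Weil's bound, $|\sum_{s\in\F_{Q_0}}\e(\varphi(\zeta s))|\le m_1\sqrt{Q_0}=o(Q_0)$. So the subset $\zeta\F_{Q_0}^*$ of $Z$ already gives (1).

Otherwise $\varphi$ is constant on $Z$, and for $j\ge1$ the coefficient $\lambda_j$ is orthogonal to the field $\F_{Q_0}(\zeta^j:\zeta\in\mu_L)$. If $\ell_i\nmid j$, this field contains a nontrivial $\ell_i$-th root of unity, which has degree $\pi_i$ over $\F_{Q_0}$. If no $\ell_i$ divides $j$, the field is therefore $K$, and $\lambda_j=0$. This gives (2).
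\end{proof}

\begin{lem}\label{complete}
If the graph has a partition into triangles, then $d(u,C)\le w$.
\end{lem}
\begin{proof}
Let $S\subseteq\Gamma$ be a partition and put $v=\prod_{b\in S}(x-b)$. We apply Lemma~\ref{sieve} to $T$, with modulus $(h/v,m)$ and $I=D_0\cup Z$. Here $\varrho\to1-R$, so $\frac12\varrho(1-\varrho)\ge c_0:=R(1-R)/3$. Let $\Omega_0\supseteq\Omega$ be the group of characters modulo $(h/v,m)$ that are constant on $D_0$.

For $\eta\in\Omega_0$, let $\tilde\eta$ be the twist that is trivial on $D_0$, and let $U$ be given by Proposition~\ref{classify}. The points of $S$ are simple roots of $h/v$, so $U$ vanishes on $S$. The values of $\tilde\eta$ on $Z$ determine the coset $\eta\Omega$. Lemma~\ref{grid}, applied to $-NU$, therefore gives $[\Omega_0:\Omega]\le|K|^{m_1+1}$.

Let $\eta\in\Omega$. Then alternative (2) of Lemma~\ref{grid} holds for $-NU$, and hence for $U$, as $p\nmid N$. Both $\gamma$ and the indicator function of $S$ satisfy~\eqref{marginal}. Consequently
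\[
\sum_{b\in\Gamma}\gamma_b\Tr_{Q/p}U(b)=\sum_{b\in S}\Tr_{Q/p}U(b)=0 .
\]
Since $M\mid w_0$ and $\psi(T)=1$, equations~\eqref{form} and~\eqref{pairing} give $\tilde\eta(T)=1$. This is condition (1) of Lemma~\ref{sieve}.

Let $\eta\in\Omega_0\setminus\Omega$. In alternative (1) of Lemma~\ref{grid} we have $\En_I(\eta)\ge Q_0$. In alternative (2), $\tilde\eta$ equals $1$ on $D_0$ and equals a nontrivial $p$-th root of unity on $Z$. Then $\En_I(\eta)\ge4N/p^2\ge Q_0$. The characters outside $\Omega_0$ are handled by Lemma~\ref{tail}. So the sum in condition (2) of Lemma~\ref{sieve} is at most
\[
|K|^{m_1+1}\big(e^{-c_0Q_0}+e^{-N^2}\big)=\exp\big(O(y^{17}\log y)-c_0y^{37}\big)<\frac1{q+1}.
\]

We obtain a product $P_1$ of $w_0$ distinct factors $x-s$, with $s\in I$, in the class of $T$ modulo $(h/v,m)$. The sets $I$ and $S$ are disjoint subsets of $\F_q^*$. So $P=vP_1$ satisfies~\eqref{goal}.
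\end{proof}

\subsection{From a close codeword to a partition}
Suppose now that $P$ and $v$ satisfy~\eqref{goal}. Let $S$ be the set of roots of $v$ in $\Sigma$, so that $|S|\le t$.

\begin{lem}\label{residue}
Let $V\in\F_Q[x]$ have degree at most $m_0/p$. If $V=0$ on $S$ and $\Tr_{Q/p}V=0$ on $Z\cup\{0\}$, then $\sum_{b\in\Gamma}\gamma_b\Tr_{Q/p}V(b)=0$.
\end{lem}
\begin{proof}
At infinity $P/v=x^{w_0}(1+O(x^{-m-1}))$, and $p\mid w_0$. Hence
\begin{equation}\label{infinity}
P'/P-v'/v=O(x^{-m-2}).
\end{equation}
In other words, the roots of $P$ and of $v$ have the same $j$-th power sum $\mathsf p_j$ for $1\le j\le m$. The roots of $P$ lie in $\F_q$, so $\mathsf p_{i+Q}^Q=\mathsf p_{Qi+1}$ for $0\le i<t$. In terms of the roots $s$ of $v$ and their multiplicities $m_s$, this says
\[
\sum_sm_s(s^q-s)\,s^{Qi}=0\qquad(0\le i<t).
\]
The elements $s^Q$ are distinct and there are at most $t$ of them. By the Vandermonde determinant, $p\mid m_s$ for every root $s\notin\F_q$.

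Put $U=V^p$ and $G=\Pi U=xg$. Each monomial $x^\nu$ of $g=(x^N-1)U$ has $\nu\le m_0$, or else $\nu\le N+m_0$ and $\nu\equiv N\pmod p$. We claim that each exponent $\alpha+Q\beta$ with $\alpha+\beta=\nu$ has a conjugate in $[0,m]$. This is clear for $\nu\le m_0$. In the remaining case with $p$ odd, the conjugates $\alpha+Q\beta$ and $\beta+Q\alpha$ have mean $(Q+1)\nu/2\le m$. With $p=2$, the number $\nu$ is odd, and we may assume that $\beta$ is even. Then $(\beta+Q\alpha)/2$ is a conjugate, and
\[
\frac13(\alpha+Q\beta)+\frac23\cdot\frac{\beta+Q\alpha}2=\frac{(Q+1)\nu}3\le m .
\]
This proves the claim. Replacing each monomial of $\vartheta H_g$ by a suitable Frobenius conjugate, we obtain $F\in\F_q[x]$ of degree at most $m$ with $\Tr_{q/p}F=\Tr_{Q/p}H_g$ on $\F_q$.

Let $f=G/(x^Q-x)+F$. We have $G'=\Pi'V^p$, and $\Pi'$ takes values in $\F_p$ on $Z\cup\{0\}$. So~\eqref{boundary} shows that
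\[
\Tr_{q/p}f(s)=0\qquad\text{for all }s\in\F_q\setminus(\Sigma\setminus S).
\]
Consider the residues of the differential $f\cdot(P'/P-v'/v)\,dx$.
\begin{itemize}
\item At infinity the residue is zero, by~\eqref{infinity} and $\deg F\le m$.
\item At $b\in\Sigma\setminus S$ we have $P/v\equiv T\pmod{(x-b)^2}$. The residue is $-G(b)T'(b)/T(b)$.
\item At any other point $s$ the function $f$ is regular, and the residue is $f(s)$ times the order of $P/v$ at $s$. This is zero if $s\notin\F_q$, and it has trace zero if $s\in\F_q$.
\end{itemize}
The residues sum to zero, and $G$ vanishes on $S$. So the left side of~\eqref{pairing} is zero. Since $\Tr_{Q/p}U=\Tr_{Q/p}V$ on $\F_Q$, the lemma follows.
\end{proof}

\begin{lem}\label{sound}
If $d(u,C)\le w$, then the graph has a partition into triangles.
\end{lem}
\begin{proof}
Let $K_i$ be the subfield of $K$ with $[K:K_i]=\pi_i$. It contains $\F_{Q_0}$ and $\mu_{L/\ell_i}$, and therefore $b^{\ell_i}\in K_i$ for all $b\in Z\cup\{0\}$. Every $z\in\Gamma^{\ell_i}$ satisfies $z^{L/\ell_i}=\theta^L$. So $z$ generates $K$, and no two elements of $\Gamma^{\ell_i}$ are conjugate over $K_i$. We say that $s\in S$ \emph{covers} the edge $z\in\mathcal T_i$ if $s^{\ell_i}$ is conjugate to $z$ over $K_i$.

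We claim that every edge is covered. Suppose that $z\in\mathcal T_i$ is not. Let $W_0$ be the product of the minimal polynomials over $K_i$ of the elements $s^{\ell_i}$, $s\in S$, and of the other elements of $\mathcal T_i$. Then $W_0(z)\ne0$. Choose $\lambda\in\F_Q$ with $\Tr_{\F_Q/K}\lambda\ne0$ and $\Tr_{\F_Q/K_i}\lambda=0$. Since $K_i(z)=K$, there is $W_1\in K_i[x]$ of degree at most $6$ such that $W=W_0W_1$ satisfies $\Tr_{Q/p}(\lambda W(z))\ne0$. Note that $\deg W\le7Jt+7t\le14y^2$.

The polynomial $V=\lambda W(x^{\ell_i})$ satisfies the hypotheses of Lemma~\ref{residue}. But by~\eqref{marginal},
\[
\sum_{b\in\Gamma}\gamma_b\Tr_{Q/p}V(b)=\sum_{z'\in\mathcal T_i}\Tr_{Q/p}(\lambda W(z'))=\Tr_{Q/p}(\lambda W(z))\ne0 .
\]
This contradiction proves the claim.

An element of $S$ covers at most one edge in each $\mathcal T_i$, and $|S|\le t=|\mathcal T_i|$. So each $s\in S$ covers exactly one edge $z_i$ in each $\mathcal T_i$, and each edge is covered exactly once. It remains to show that $z_1,z_2,z_3$ form a triangle.

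Write $s^{\ell_i}=\phi_i(z_i)$ with automorphisms $\phi_i$ of $K$. Then $s\in K$, since $\ell_1$ and $\ell_2$ are coprime. Also $s^L=\phi_i(\theta^L)$ for each $i$. As $\theta^L$ generates $K$, the three $\phi_i$ are the same automorphism $\phi$. The point $b=\phi^{-1}(s)$ satisfies $b^L=\theta^L$ and $b^{\ell_i}=z_i$. Thus $b\in\Gamma$ is a triangle with edges $z_1,z_2,z_3$.
\end{proof}

Lemmas~\ref{complete} and~\ref{sound} prove Theorem~\ref{reduction}.

\subsection{Proofs of the hardness theorems}

\begin{proof}[Proof of Theorem~\ref{main:NP}]
The problem is in NP, since a close codeword is a certificate. Put $J=\lceil1/\varepsilon\rceil$. Given a tripartite graph, let $y$ be the least power of $p$ that exceeds $J$, the number of edges, and the constant required in Theorem~\ref{reduction}. Then $q=y^{7770J}$ is polynomial in the size of the graph, and $\delta\le y^{53}\sqrt q\le n^{1/2+\varepsilon}$. The result follows from Proposition~\ref{colbourn}.
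\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:ETH}]
By Proposition~\ref{colbourn}, a 3-SAT instance with $\nu$ variables reduces to a tripartite graph with at most $\nu^{c_2}$ edges, for a constant $c_2\ge1$. Apply Theorem~\ref{reduction} with $\nu^{c_2}\le y<p\nu^{c_2}$ and $J=\lceil\sqrt\nu\rceil$. Then $\sqrt\nu\le\log n=O(\sqrt\nu\log\nu)$. For large $\nu$ the gap is at most $\sqrt n(\log n)^{c_1}$, with $c_1=107c_2$. An algorithm polynomial in $n$ would solve 3-SAT in time $2^{O(\sqrt\nu\log\nu)}$, contrary to ETH.
\end{proof}

\begin{rem}
\begin{enumerate}
\item Theorem~\ref{main:P} concerns the decision problem only. By~\cite{CW07,CW10}, finding the codeword can be as hard as a discrete logarithm even for gaps in that range.
\item The reduction depends on the subfields of $\F_q$, and we prove no hardness result for full-length codes over prime fields. It would be interesting to know whether the threshold is larger there.
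\end{enumerate}
\end{rem}

\end{document}
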